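\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\rit{\mathbb{R}}
\def\cit{\mathbb{C}}
\def\tit{\mathbb{T}}
\def\eps{\varepsilon}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\centerline{\Large \bf Rigidity and flexibility of travelling waves}

\bigskip

\centerline{\Large \bf of the Euler equations near a shear layer}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsubsection*{Abstract}

In this article we determine which real analytic, non periodic shear profiles in a channel are $C^\infty$ limits of non shear travelling waves of the two dimensional Euler equations. The profile must be odd about a critical layer and change sign nowhere else, and it must either carry a neutral mode or vanish there to order at least five. In particular, for odd $n \ge 5$, non shear steady flows accumulate at $(y^n,0)$ in every Gevrey norm, which disproves a conjecture of T. Drivas and M. Nualart. The construction at zeros of order at least five uses the localization property of Rayleigh equation near an extremal velocity, found by D. Bian and E. Grenier.


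\section{Introduction}


We consider the incompressible Euler equations
\beq \label{Euler}
\partial_t u + (u \cdot \nabla) u + \nabla p = 0, \qquad \nabla \cdot u = 0
\eeq
in the channel $M = \tit \times [-1,1]$, where $\tit = \rit / 2\pi \mathbb{Z}$, with
\beq \label{wall}
u_2 = 0 \qquad \hbox{for} \qquad y = \pm 1.
\eeq
Every shear flow $(U(y),0)$ is a solution. We ask for which profiles $U$ all the travelling waves which are close to $(U,0)$, in a smooth topology, are again shear flows.

This is the first question to answer in the study of nonlinear inviscid damping, since a non shear travelling wave never relaxes to a shear flow. Damping has been proved for Gevrey perturbations of Couette flow \cite{BM} and of a class of strictly monotone flows without eigenvalues \cite{IJ,MZ}.

\medskip

F. Hamel and N. Nadirashvili \cite{HN} proved that a steady flow without stagnation point is a shear flow. When $U$ vanishes, the answer depends on the profile and on the topology. Z. Lin and C. Zeng \cite{LZ} showed that Couette flow is isolated from non shear waves in $H^s$ vorticity for $s > 3/2$, but not for $s < 3/2$. M. Coti Zelati, T. Elgindi and K. Widmayer \cite{CEW} showed that Poiseuille flow is isolated in high regularity, which fails in low regularity \cite{CL}, and that Kolmogorov flow on the square torus is not isolated.

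Smooth cat's eyes are known to bifurcate from neutral modes of odd profiles \cite{LL,LZ}. D. Sinambela and W. Zhao \cite{SZ} constructed them near certain strictly monotone profiles, in Sobolev spaces whose index grows with the number of even derivatives vanishing at the critical layer. The structure of analytic steady flows in other domains is studied in \cite{EHSX,HXZ}.

The most general local rigidity result that we know of is due to C. Gui, C. Xie and H. Xu \cite{GXX} and to T. Drivas and M. Nualart \cite{DN}: if $U'' \ne 0$ at the zeros of $U$, then steady flows which are $C^2$ close to $(U,0)$ are shear flows. This leaves open the case of a zero which is an inflection point, or which is degenerate. For the model profiles $U = y^n$, it is proved in \cite{DN} that non shear steady flows accumulate at $(U,0)$ in $C^{n-}$. The authors conjecture, after their Theorem 1.3, that this is optimal, namely that for $n > 2$ every steady flow close enough to $(y^n,0)$ in $C^n$ is a shear flow. They also suggest that the local parity of the profile should play a role.

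\medskip

The purpose of this paper is to give a necessary and sufficient condition for rigidity, valid for every analytic profile which is not periodic, with no assumption on its monotonicity, its critical points or its spectrum. It turns out that a neutral mode is neither necessary nor sufficient for the existence of nearby waves. The conjecture of \cite{DN} holds for $n = 3$ and fails for every odd $n \ge 5$, not only in $C^n$ but in every Gevrey class.

\medskip

One step of our construction uses the work of D. Bian and E. Grenier \cite{BG} on the linearized equations. From the explicit long wave solutions
\beq \label{explicit}
U - c, \qquad (U - c) \int {dy \over (U - c)^2}
\eeq
of Rayleigh equation, they deduce that an extremal layer whose velocity $c_{extr}$ is close to $c$ amplifies the solutions by $|c - c_{extr}|^{-3/2}$ and separates the two sides of the channel. We use this localization property as follows: two such layers trap a neutral mode between them, and a zero of order five is just degenerate enough to be unfolded into two extremal layers and one simple zero. A maximum principle for the slope of the velocity, which resembles this property, gives the compactness needed for rigidity at zeros of any order. The other main ingredient is algebraic: the existence of a point where the velocity is vertical forces the limiting profile to be odd.

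\subsubsection*{Notation}

We write $f \lesssim g$ for $|f| \le C |g|$, where $C$ does not depend on the index of the sequence under study. All flows are $C^\infty$ on $M$. Partial derivatives are often written as subscripts. The Gevrey norms are
$$
\| u \|_{\sigma,\rho} = \sup_\beta {\rho^{|\beta|} \over (|\beta|!)^\sigma} \| \partial^\beta u \|_{L^\infty(M)}, \qquad \sigma > 1, \quad \rho > 0 .
$$


\section{Setup and main results}


A travelling wave of speed $c \in \rit$ is a solution of (\ref{Euler},\ref{wall}) of the form $u(x - ct,y)$. If $u = (c + w,v)$, then $(w,v)$ is a steady flow. We write
$$
w = \psi_y, \qquad v = - \psi_x, \qquad \omega = \Delta \psi .
$$
As $\Delta w = \omega_y$ and $\Delta v = - \omega_x$, the steady equation has the two forms
\beq \label{steady}
w \, \omega_x + v \, \omega_y = 0, \qquad w \Delta v = v \Delta w .
\eeq
The flow is a shear flow if and only if $v \equiv 0$. A {\it vertical point} is a point where $w = 0$ and $v \ne 0$.

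We say that $U$ is {\it flexible at speed $c$} if there exist non shear travelling waves, with speeds tending to $c$, which converge to $(U,0)$ in $C^\infty(M)$. We say that $U$ is {\it rigid} if there exist $N$ and $\eps > 0$ such that every travelling wave, of any speed, with $\| u - (U,0) \|_{C^N} \le \eps$ is a shear flow.

\medskip

\noindent Assumption (A1): {\it $U$ is real analytic in a neighbourhood of $[-1,1]$ and is not constant.}

\medskip

Given $c$, we set $W = U - c$. A point $y_0 \in [-1,1]$ is a {\it centre} of $W$ if
$$
W(y_0 + s) = - W(y_0 - s)
$$
for small $s$. Its {\it order} is the order of vanishing of $W$ at $y_0$, which is odd.

\medskip

\noindent Assumption (A2): {\it $W$ has at most one centre.}

\medskip

If $W$ has two centres, successive reflections extend $U$ to a periodic analytic function on $\rit$. Hence (A2) holds at every speed as soon as $U$ has no such extension. It also holds at every speed if $U$ is monotone.

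A {\it neutral mode} of $W$ is a nonzero $\phi \in H^2 \cap H^1_0(-1,1)$ which solves Rayleigh equation
\beq \label{Ray}
W (\phi'' - k^2 \phi) = W'' \phi
\eeq
for some integer $k \ge 1$. In other words, $c$ is an eigenvalue of the linearized equations, with square integrable vorticity.

We begin with two properties of vertical points.

\begin{proposition} \label{localization} (Nonlinear localization principle) \\
Let $(w,v)$ be a steady flow.

(i) Every connected component of $\{ v \ne 0 \}$ contains a vertical point.

(ii) Let $S = \tit \times [a,b] \subset M$ contain no vertical point, and let $\Theta \ge 0$. If $|v| \le \Theta |w|$ on $\partial S$, then $|v| \le \Theta |w|$ in $S$.
\end{proposition}

Part (i) is a local form of a theorem of \cite{GXX}, which states that the velocity of a non shear flow takes every direction. It shows that the speed of a non shear wave lies in the range of $u_1$. Therefore $U$ is rigid if and only if it is flexible at no speed. Part (ii) says that, in the absence of vertical points, $v$ is as small as $w$ near a zero of $W$, whatever the order of this zero.

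\begin{proposition} \label{symmetry} (Symmetry of the critical layer) \\
Assume (A1). Let $(w_j,v_j)$ be steady flows which converge to $(W,0)$ in $C^\infty(M)$, and let $(x_j,y_j)$ be a vertical point of $(w_j,v_j)$. If $y_j \to y_0$, then $y_0$ is a centre of $W$.
\end{proposition}

Our main result is the following.

\begin{theorem} \label{main} (Characterization of the flexible profiles) \\
Assume (A1) and (A2). Then $U$ is flexible at speed $c$ if and only if the three following conditions hold:

(C1) $W$ has a centre $y_0$;

(C2) $W$ changes sign at no point of $(-1,1) \setminus \{ y_0 \}$;

(C3) either the order of $y_0$ is at least $5$, or $W$ has a neutral mode.

\noindent In this case the waves can be chosen real analytic, of speed exactly $c$, and convergent to $(U,0)$ in every Gevrey norm.
\end{theorem}

The necessity of (C1) does not use (A2). Thus an analytic profile which has no point of odd symmetry is rigid, whatever its spectrum. This applies for instance to all nonconstant polynomials of even degree.

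\begin{corollary} \label{power} (Power laws) \\
Let $U = y^n$ with $n \ge 2$.

(i) If $n \ge 5$ is odd, there exist real analytic non shear steady flows which converge to $(U,0)$ in every Gevrey norm. However, Rayleigh equation has no nonzero solution in $H^2 \cap H^1_0$, for any $c \in \cit$ and any $k \ge 1$.

(ii) If $n = 3$, then $U$ is rigid, and every steady flow close enough to $(U,0)$ in $C^3$ is a shear flow.

(iii) If $n$ is even, then $U$ is rigid, and every steady flow close enough to $(U,0)$ in $C^N$, with $N = n(n-2) + 2$, is a shear flow.
\end{corollary}

By (i), nonlinear inviscid damping fails in every Gevrey neighbourhood of the monotone flow $(y^5,0)$, which has neither unstable nor neutral modes.

Three points are left open. We do not know whether $N$ can be lowered to $n$ in (iii) when $n \ge 4$. We do not characterize the speeds at which a periodic profile has several centres. Finally, the radius of analyticity of our waves is not controlled, so that nothing is claimed in a fixed analytic norm.

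\medskip

Section $3$ produces neutral modes for profiles close to $W$, and section $4$ turns them into steady flows, which gives the ``if'' part of Theorem \ref{main}. In section $5$ we prove Propositions \ref{localization} and \ref{symmetry} and study centres of order $3$. The ``only if'' part and Corollary \ref{power} are proved in section $6$.


\section{Study of Rayleigh equation}


\subsection{Between two zeros}


With $\phi = W \theta$, equation (\ref{Ray}) reads
\beq \label{Raytheta}
(W^2 \theta')' = k^2 W^2 \theta .
\eeq
A zero $z$ of $W$ of order $m \ge 2$ is a regular singular point of (\ref{Ray}), with exponents $m$ and $1 - m$. A solution which is bounded on one side of $z$ therefore satisfies, on this side,
\beq \label{Frobenius}
\phi = O(|y - z|^m).
\eeq

\begin{lemma} \label{between}
Assume that $W \ne 0$ on $(a,b)$. Let $\phi \in C^1([a,b])$ solve (\ref{Ray}) on $(a,b)$ for some real $k$, with $\phi(a) = \phi(b) = 0$. Then $\phi$ is a multiple of $W$, and $\phi \equiv 0$ if $k \ne 0$.
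\end{lemma}

\begin{proof}
We may take $\phi$ real. The function $\theta = \phi / W$ is bounded, by (\ref{Frobenius}) at a multiple zero of $W$, and because $\phi$ is $C^1$ at any other end point. Hence $W^2 \theta \theta' = \theta (W \phi' - W' \phi)$ tends to $0$ at $a$ and $b$. Multiplying (\ref{Raytheta}) by $\theta$ gives $\int_a^b W^2 (\theta'^2 + k^2 \theta^2) = 0$.
\end{proof}

We call a profile $Z$ {\it admissible} if it is analytic, odd about a point $z \in (-1,1)$, and if $Z(y) / (y - z) > 0$ for $|y - z| \le 1 + |z|$. The operator
$$
L_Z = - \partial_y^2 + {Z'' \over Z}
$$
then has an analytic potential. Let $\mu(Z)$ be its lowest Dirichlet eigenvalue on $[-1,1]$.

{\it All its other eigenvalues are positive.} Indeed, any other eigenfunction has an interior zero $y_1$, and one of the intervals $(-1,y_1)$, $(y_1,1)$ does not contain $z$. If the eigenvalue were $\le 0$, Lemma \ref{between} would make the eigenfunction a multiple of $Z$ on this interval. This is impossible, since $Z(\pm 1) \ne 0$.

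The goal of this section is the following statement.

\begin{proposition} \label{crossing}
Assume (C1), (C2) and (C3). Up to a change of sign of $W$, there exists a complex neighbourhood ${\cal O}$ of $[-1,1]$ with the following property. For every $\eps > 0$ there exist an integer $k \ge 1$ and a family $(W_t)_{t_0 \le t \le t_1}$ of admissible profiles, which together with their centres are analytic in $t$, such that $\sup_{\cal O} |W_t - W| \le \eps$ and
\beq \label{cross}
\mu(W_{t_0}) < - k^2 < \mu(W_{t_1}).
\eeq
\end{proposition}

The change of sign is harmless, since $(-w,-v)$ is steady whenever $(w,v)$ is. By oddness, $W$ extends analytically to a neighbourhood of $|y - y_0| \le 1 + |y_0|$. Using (C2), we may thus write
$$
W(y_0 + s) = s^n H(s),
$$
where $H$ is even and analytic, $H(0) > 0$, and $H(s) \ge 0$ for $|s| \le 1 + |y_0|$.


\subsection{Near a centre of order at least five}


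\subsubsection*{\it Step $1$: A mode trapped between two extremal layers}

For $\kappa > 0$ let
$$
P(z) = z \Bigl( (z^2 - 1)^2 + \kappa \Bigr) (z^2 + 1)^{(n-5)/2} .
$$
This odd polynomial has degree $n$, and its only real zero is $0$, with $a := P'(0) = 1 + \kappa$. For small $\kappa$ it has two extremal layers near $z = \pm 1$, whose velocities are of order $\kappa$. Following (\ref{explicit}), we set
$$
\varphi(z) = P(z) \int_z^2 {d\zeta \over P(\zeta)^2}, \qquad 0 < z \le 2 .
$$
Then $\varphi'' = (P''/P) \varphi$ and $\varphi(2) = 0$. Near $z = 0$,
$$
\varphi(z) = {1 \over a} + a J z + O(z^2), \qquad
J = \int_0^2 \Bigl( {1 \over P(\zeta)^2} - {1 \over a^2 \zeta^2} \Bigr) d\zeta - {1 \over 2 a^2} .
$$
We extend $\varphi$ to an even function of $H^1_0(-2,2)$. An integration by parts gives
\beq \label{negative}
\int_{-2}^2 \Bigl( \varphi'^2 + {P'' \over P} \varphi^2 \Bigr) dz = - 2 \varphi(0) \varphi'(0^+) = - 2 J .
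\eeq
As $\kappa \to 0$, the integrand of $J$ stays bounded on $[0,1/2]$, while the neighbourhood of $\zeta = 1$ gives a positive contribution of order $\kappa^{-3/2}$. This is the amplification factor of \cite{BG}. We fix $\kappa$ so small that $J > 0$.

\subsubsection*{\it Step $2$: Rescaling}

For small $\delta > 0$, let $y_\delta = y_0$ if $|y_0| < 1$, and $y_\delta = (1 - 3 \delta) y_0$ if $|y_0| = 1$. We define
$$
W_\delta(y_\delta + s) = \delta^n P(s / \delta) \, \bigl( H(s) + \delta \bigr).
$$
This profile is admissible. Since $\delta^n P(s/\delta)$ is a polynomial in $(s,\delta)$ which equals $s^n$ at $\delta = 0$, $W_\delta$ tends to $W$ uniformly on a fixed complex neighbourhood of $[-1,1]$.

As $H$ is even and $H(0) > 0$, we have, uniformly for $|z| \le 2$,
$$
\delta^2 \, {W_\delta'' \over W_\delta}(y_\delta + \delta z) \longrightarrow {P'' \over P}(z).
$$
The test function $\varphi((y - y_\delta)/\delta)$ and (\ref{negative}) then show that $\mu(W_\delta) \to - \infty$ as $\delta \to 0$. Given a small $t_1$, we choose $k \ge 1$ such that $-k^2 < \mu(W_{t_1})$, and then $t_0 \in (0,t_1)$ such that $\mu(W_{t_0}) < - k^2$. This proves Proposition \ref{crossing} when $n \ge 5$.


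\subsection{In the presence of a neutral mode}


Let now $\phi$ be a real neutral mode, with wave number $k$. By (C2), a zero of $W$ other than $y_0$ is multiple or lies on a wall, and $\phi$ vanishes there. If $y_0$ were multiple or on a wall, Lemma \ref{between} would give $\phi \equiv 0$. Hence $n = 1$ and $|y_0| < 1$.

Let $I$ be the largest open subinterval of $(-1,1)$ containing $y_0$ on which $H(y - y_0) > 0$. By Lemma \ref{between}, $\phi = 0$ outside $I$. Moreover $\phi$ has no zero in $I$. Otherwise, by the same lemma, it would vanish between this zero and one end of $I$, and thus on all of $I$, where $W''/W$ is analytic. We may therefore assume that $\phi > 0$ in $I$.

With $s = y - y_0$, we introduce
$$
W_{\eta,t} = s \, \bigl( H(s) + \eta s^2 \bigr) e^{t s^2} .
$$
These profiles are admissible for $\eta > 0$, and all have the slope $H(0)$ at $y_0$. It suffices to prove that, for every $\tau > 0$ and every small enough $\eta > 0$,
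\beq \label{goal}
\mu(W_{\eta,-\tau}) < - k^2 < \mu(W_{\eta,0}).
\eeq

Let $Z$ be one of these profiles, with $\eta \ge 0$. Let $\theta$ be such that $s \theta$ is smooth on $[-1,1]$, with value $\ell$ at $y_0$, and $\theta(\pm 1) = 0$. We set
$$
E_Z(\theta) = \lim_{r \to 0} \Bigl[ \int_{|s| > r} Z^2 (\theta'^2 + k^2 \theta^2) \, dy - {2 H(0)^2 \ell^2 \over r} \Bigr] .
$$
The subtracted term does not depend on $Z$, so $E_Z(\theta)$ increases with $Z^2$. If $\varphi = Z \theta$, then
$$
Z^2 \theta'^2 = \varphi'^2 + {Z'' \over Z} \varphi^2 - \Bigl( {Z' \over Z} \varphi^2 \Bigr)' .
$$
Thus, when $y_0$ is the only zero of $Z$ on the support of $\theta$,
\beq \label{form}
E_Z(\theta) = \int_{-1}^1 \Bigl[ \varphi'^2 + \Bigl( k^2 + {Z'' \over Z} \Bigr) \varphi^2 \Bigr] dy .
\eeq
As $\phi$ is a positive solution of (\ref{Ray}) in $I$, it follows that, for $\theta$ compactly supported in $I$,
\beq \label{ground}
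E_W(\theta) = \int_I \phi^2 \, \Bigl| \Bigl( {W \theta \over \phi} \Bigr)' \Bigr|^2 dy \ge 0 .
\eeq
Let $\chi_\delta \in C_c^\infty(I)$ equal $1$ at distance larger than $\delta$ from $\partial I$, with $0 \le \chi_\delta \le 1$ and $\chi_\delta' \lesssim \delta^{-1}$.

For the first inequality of (\ref{goal}), we take $\theta = \chi_\delta \phi / W$. By (\ref{ground}), $E_W(\theta) = \int \phi^2 \chi_\delta'^2 = O(\delta)$. Hence
$$
E_{W_{0,-\tau}}(\theta) \le O(\delta) - k^2 \int_I \bigl( 1 - e^{-2 \tau s^2} \bigr) \chi_\delta^2 \phi^2 \, dy ,
$$
which is negative for some $\delta > 0$. We fix this $\delta$. Since $W_{\eta,-\tau}^2 - W_{0,-\tau}^2 = O(\eta s^4)$, we still have $E_{W_{\eta,-\tau}}(\theta) < 0$ for small $\eta$, and we conclude with (\ref{form}).

For the second one, let $\phi_\eta$ be the normalized ground state of $L_{W_{\eta,0}}$ and let $\theta = \phi_\eta / W_{\eta,0}$. At each end of $I$, either $W$ or $\theta$ vanishes. Thus $E_W(\chi_\delta \theta)$ converges, as $\delta \to 0$, to the expression $E_W(\theta)$ with the integral restricted to $I$. This limit is nonnegative by (\ref{ground}). As $W_{\eta,0}^2 > W^2$ for $s \ne 0$, it is strictly smaller than
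$$
E_{W_{\eta,0}}(\theta) = \mu(W_{\eta,0}) + k^2 .
$$
This gives (\ref{goal}) and completes the proof of Proposition \ref{crossing}.


\section{Construction of the waves}


We now prove the ``if'' part of Theorem \ref{main}. As in \cite{LL,LZ,SZ}, we bifurcate from a neutral mode of a semilinear elliptic equation. We work in a space of analytic functions in order to reach the Gevrey norms.

Let $W_t$ and $k$ be given by Proposition \ref{crossing}, and let $y_t$ be the centre of $W_t$. The simple eigenvalue $\mu(t) = \mu(W_t)$ is analytic in $t$. By (\ref{cross}), $\mu + k^2$ has an isolated zero $t_*$ at which it changes sign. From now on $t$ is close to $t_*$.

\subsubsection*{\it Step $1$: The vorticity function}

Let $\Psi_t(y) = \int_{y_t}^y W_t$ and $s = y - y_t$. By oddness, $\Psi_t = A_t(s^2)$ and $W_t' = B_t(s^2)$, with $A_t$ and $B_t$ analytic. By admissibility, $A_t' > 0$ on $[0,(1 + |y_t|)^2]$. Hence $F_t = B_t \circ A_t^{-1}$ is holomorphic on a fixed complex neighbourhood of $\Psi_{t_*}([-1,1])$, is analytic in $t$, and satisfies
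$$
\Psi_t'' = F_t(\Psi_t), \qquad F_t'(\Psi_t) = V_t := W_t'' / W_t .
$$
Any solution of $\Delta \psi = F_t(\psi)$ which is constant on each wall is the stream function of a steady flow. With $\psi = \Psi_t + \eps \zeta$, where $\zeta = 0$ on the walls, this equation becomes
\beq \label{semilinear}
(- \Delta + V_t) \zeta + \eps {\cal N}(\zeta) = 0, \qquad
{\cal N}(\zeta) = \sum_{m \ge 2} \eps^{m-2} {F_t^{(m)}(\Psi_t) \over m!} \, \zeta^m .
\eeq

\subsubsection*{\it Step $2$: The linear problem}

We work with functions which are $2\pi/k$ periodic in $x$. The Dirichlet eigenvalues of $- \Delta + V_t$ are the sums of some $m^2 k^2$, $m \ge 0$, and of an eigenvalue of $L_{W_t}$. Since $\mu(t_*) = -k^2$ is the only nonpositive eigenvalue of $L_{W_{t_*}}$, they all stay away from $0$, except $\mu(t) + k^2$.

The corresponding eigenspace is spanned by $e_t = \phi_t(y) \cos kx$ and $\partial_x e_t$, where $\phi_t$ is the ground state and $\| e_t \|_{L^2} = 1$. Let $\Pi_t$ be the orthogonal projection on it. Let $\xi = R_t f$ be the solution of
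$$
(- \Delta + V_t) \xi = f - \Pi_t f, \qquad \Pi_t \xi = 0, \qquad \xi(x,\pm 1) = 0 .
$$
By Schauder estimates, $R_t$ maps $C^{1/2}$ to $C^{2,1/2}$, continuously in $t$. It commutes with $\partial_x$ and preserves parity in $x$.

Let $X$ be the space of functions which are even and $2\pi/k$ periodic in $x$, such that
$$
\| \zeta \|_X = \sum_{a,b \ge 0} {r^{a+b} \, 2^{-b} \over (a+b)!} \, \| \partial_x^a \partial_y^b \zeta \|_{C^{1/2}} < \infty .
$$
By Leibniz' formula, $X$ is a Banach algebra. For $r$ small enough, Cauchy estimates show that $\Psi_t$, $V_t$ and $e_t$ are continuous in $t$ with values in $X$, with bounds which do not increase when $r$ decreases, and that $\| F_t^{(m)}(\Psi_t) / m! \|_X \le C^{m+1}$.

We claim that $R_t$ is bounded on $X$. Let $\xi = R_t f$. The terms of $\| \xi \|_X$ with $b \le 1$ have a sum $\lesssim \| f \|_X$, by the Schauder estimate for $\partial_x^a \xi = R_t \partial_x^a f$. For the other terms we use $\xi_{yy} = - \xi_{xx} + V_t \xi - f + \Pi_t f$, which bounds their sum by
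$$
{1 \over 4} \| \xi \|_X + {r^2 \over 4} \Bigl( \| V_t \|_X \| \xi \|_X + \| f - \Pi_t f \|_X \Bigr).
$$
The same bound holds when all the sums are restricted to $a + b \le K$, in which case they are finite. For small $r$ we absorb the terms in $\xi$ and let $K \to \infty$, which proves the claim. The same argument applied to $(R_t - R_{t'}) f$ shows that $R_t$ is continuous in $t$ as an operator on $X$.

\subsubsection*{\it Step $3$: Conclusion}

We look for $\zeta = e_t + \xi$ with $\Pi_t \xi = 0$. Then (\ref{semilinear}) is equivalent to
$$
\xi = - \eps R_t {\cal N}(e_t + \xi), \qquad
\mu(t) + k^2 + \eps \int_M {\cal N}(e_t + \xi) \, e_t = 0 .
$$
For small $\eps$, the first equation has a solution $\xi(\eps,t) = O(\eps)$ in $X$, continuous in $t$, by the contraction principle. The second one then reads $\mu(t) + k^2 + O(\eps) = 0$. By the intermediate value theorem it has a solution $t(\eps)$ which tends to $t_*$.

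We obtain analytic stream functions which converge to $\Psi_{t_*}$ in $X$. They depend on $x$, since their component on $e_{t(\eps)}$ equals $\eps \ne 0$. The associated flows converge to $(W_{t_*},0)$ in every Gevrey norm.

Finally, for each $j \ge 1$, we apply Proposition \ref{crossing} with accuracy $1/j$, and we select one of these flows at distance at most $1/j$ from $(W_{t_*},0)$ in the norm $\| \cdot \|_{1 + 1/j, \, j}$. This sequence converges to $(W,0)$ in every Gevrey norm. Adding $(c,0)$ gives the desired travelling waves.


\section{Study of steady flows}


\subsection{Proof of Proposition \ref{localization}}


Both parts follow from the next lemma, which rests on the classical Picone identity.

\begin{lemma} \label{Picone}
Let $(w,v)$ be a steady flow, let $\theta_0 \in \rit$ and $h = v - \theta_0 w$. Let $D$ be a connected open subset of the interior of $M$, in which neither $w$ nor $h$ vanishes, and such that $h = 0$ on $\partial D$. Then $v = 0$ in $D$.
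\end{lemma}

\begin{proof}
By (\ref{steady}), $w \Delta h = h \Delta w$. We may assume that $h > 0$ in $D$. The function $h_\eps = (h - \eps)_+$ is Lipschitz with compact support in $D$, and
$$
w^2 \Bigl| \nabla {h_\eps \over w} \Bigr|^2 = |\nabla h_\eps|^2 - \nabla \Bigl( {h_\eps^2 \over w} \Bigr) \cdot \nabla w .
$$
Integrating by parts,
$$
\int_D w^2 \Bigl| \nabla {h_\eps \over w} \Bigr|^2
= \int_D \Bigl( - h_\eps + {h_\eps^2 \over h} \Bigr) \Delta h
= - \eps \int_D {h_\eps \over h} \Delta h = O(\eps).
$$
By Fatou's lemma, $h/w$ is constant in $D$. Thus $v = \theta_1 w$ in $D$ for some $\theta_1 \ne \theta_0$, and $w = h / (\theta_1 - \theta_0)$ vanishes on $\partial D$.

By incompressibility, $w_x + \theta_1 w_y = 0$ in $D$. Hence $w$ keeps a constant nonzero value along any line of slope $\theta_1$ issued from a point of $D$, and such a line cannot reach $\partial D$. As $y$ is bounded, $\theta_1 = 0$.
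\end{proof}

If a component of $\{ v \ne 0 \}$ contained no zero of $w$, the lemma with $\theta_0 = 0$ would give a contradiction. This proves (i).

For (ii), let $D$ be a component of the set of interior points of $S$ where $w \ne 0$ and $v / w > \Theta$. At a point of $\partial D$, either $w \ne 0$ and then $v / w = \Theta$, or $w = 0$ and then $v = 0$, since $S$ contains no vertical point. The lemma with $\theta_0 = \Theta$ gives $v = 0$ in $D$, which is absurd. The set where $v / w < - \Theta$ is empty for the same reason.


\subsection{Proof of Proposition \ref{symmetry} \label{secsym}}


We use the semicontinuity of the double point ideal of a plane curve, a classical tool of singularity theory. The curve is here the image of a vertical line by $(\psi,\omega)$. Let
$$
f_j(s) = \psi_j(x_j,y_j + s) - \psi_j(x_j,y_j), \qquad g_j(s) = \omega_j(x_j,y_j + s),
$$
which we regard as formal Taylor series at $s = 0$. Their coefficients converge to those of
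$$
f(s) = \int_{y_0}^{y_0 + s} W, \qquad g(s) = f''(s).
$$
We have $f_j'(0) = 0$, and thus $f'(0) = 0$. Since $\nabla \psi_j \ne 0$ at a vertical point, $\omega_j$ is a smooth function of $\psi_j$ near it. Hence $g_j = F_j \circ f_j$ for some formal series $F_j$, on which we have no bound.

In the ring ${\cal R} = \cit[[s_1,s_2]]$, with maximal ideal $\mathfrak m$, we define
$$
A_j = {f_j(s_1) - f_j(s_2) \over s_1 - s_2}, \qquad B_j = {g_j(s_1) - g_j(s_2) \over s_1 - s_2},
$$
and similarly $A$ and $B$ from $f$ and $g$. Then $A_j \in \mathfrak m$, and $B_j$ is a multiple of $A_j$. For $K \ge 1$, let
$$
d_K(A,B) = \dim {\cal R} / \bigl( (A,B) + \mathfrak m^K \bigr).
$$
This is the codimension of the range of $(a,b) \mapsto a A + b B$ in the finite dimensional space ${\cal R} / \mathfrak m^K$. It is therefore an upper semicontinuous function of the coefficients of $A$ and $B$ of degree less than $K$.

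Multiplication by $A_j$ vanishes on $\mathfrak m^{K-1} / \mathfrak m^K$, which has dimension $K$. Thus $d_K(A_j,B_j) \ge K$, and in the limit
\beq \label{colength}
d_K(A,B) \ge K .
\eeq

Now $A$ and $B$ are convergent series. If they had no common zero in a punctured neighbourhood of $0$ in $\cit^2$, the analytic Nullstellensatz would give $\mathfrak m^{K_0} \subset (A,B)$ for some $K_0$, and $d_K(A,B)$ would be bounded in $K$. Hence $A$ and $B$ vanish on a nonconstant holomorphic curve $\tau \mapsto (s_1(\tau),s_2(\tau))$ issued from the origin. Along this curve,
$$
f(s_1) = f(s_2), \qquad f''(s_1) = f''(s_2).
$$
As $f$ is not constant, neither $s_1$ nor $s_2$ is constant. Differentiating the first relation gives
\beq \label{diff}
f'(s_1) \, \dot s_1 = f'(s_2) \, \dot s_2 .
\eeq
We multiply (\ref{diff}) by the second relation and integrate, which leads to $f'(s_1)^2 = f'(s_2)^2$. Using (\ref{diff}) again, $\dot s_1^2 = \dot s_2^2$, so that $s_1 = s_2$ or $s_1 = - s_2$ identically.

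The first case is impossible, since $A(s,s) = f'(s) \not\equiv 0$. Therefore $f$ is even, which means that $y_0$ is a centre of $W$.


\subsection{Near a centre of order three}


We say that a flow has {\it finite type} if, at each point of $M$, some derivative $\partial_y^m w$, $m \ge 0$, does not vanish. We will use the following unique continuation property, which is proved in the Appendix.

\begin{lemma} \label{UC}
If a steady flow has finite type and if $v$ vanishes in a neighbourhood of one wall, then $v \equiv 0$.
\end{lemma}

For a steady flow of finite type, $\omega$ is constant on each wall. Indeed, if $\omega_x \ne 0$ at a point of a wall, the nearby level curves of $\omega$ cross this wall. As $\psi$ is constant on these curves and on the wall, the flow would vanish on an open set.

The next lemma shows that a zero of order three cannot trap a wave. Curves of stagnation points also play a central role in \cite{DN,EHSX}.

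\begin{lemma} \label{cubic}
Let $(w,v)$ be a non shear steady flow of finite type, whose vertical points all lie in $S = \tit \times [a,b]$. Assume that, for some $\lambda > 0$,
$$
\omega_{yy} \ge \lambda, \qquad |\omega_{xx}| \le \lambda / 2 \qquad \hbox{in} \quad S .
$$
Assume that $w$ and $\omega_y$ are negative on $y = a$, and that either they are positive on $y = b$, or $b = 1$. Then $v \Delta v \ge 0$ in $S$.
\end{lemma}

\begin{proof}
The main point is to prove that $w \ne 0$ at the interior points of $S$ where $\omega_y \ne 0$. Assume on the contrary that $w(q) = 0$ and $\omega_y(q) \ne 0$ at such a point $q$. By (\ref{steady}), $v(q) = 0$.

\subsubsection*{\it Step $1$: A closed curve of stagnation points}

Let $\omega_* = \omega(q)$. Let ${\cal C}$ be the component through $q$ of the set of interior points of $S$ where $\omega = \omega_*$ and $\nabla \omega \ne 0$. Near each point of ${\cal C}$ we have $\psi = G(\omega)$ with $G$ smooth, and $\nabla \psi = G'(\omega) \nabla \omega$. The stagnation points thus form an open and closed subset of ${\cal C}$. Hence $w = v = 0$ on ${\cal C}$, and $G'(\omega_*) = 0$. Moreover
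\beq \label{G}
\omega = G'(\omega) \Delta \omega + G''(\omega) |\nabla \omega|^2 .
\eeq
If $G''(\omega_*) \ne 0$, this gives $|\nabla \omega|^2 = \omega_* / G''(\omega_*)$ on ${\cal C}$. If $G''(\omega_*) = 0$, the gradient of (\ref{G}) gives $G'''(\omega_*) |\nabla \omega|^2 = 1$ on ${\cal C}$. In both cases $|\nabla \omega|$ is locally constant, so
\beq \label{gamma}
|\nabla \omega| = \gamma > 0 \qquad \hbox{on} \quad {\cal C}.
\eeq
The curve ${\cal C}$ cannot approach an edge of $S$ on which $w \ne 0$. It cannot approach a wall either: at the limit point we would have $\nabla \omega \ne 0$, and the level set of $\omega$ would locally be the wall itself. By (\ref{gamma}), ${\cal C}$ is therefore a compact curve in the interior of $S$.

\subsubsection*{\it Step $2$: This curve is a graph}

Assume that $\omega_y = 0$ at $(x_1,y_1) \in {\cal C}$. Up to a reflection in $x$, $\omega_x = - \gamma$ at this point. Then
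\beq \label{horizontal}
\omega(x_1 + \sigma,y_1) \le \omega_* - \gamma \sigma + {\lambda \sigma^2 \over 4} < \omega_* \qquad \hbox{for} \quad 0 < \sigma \le {2 \gamma \over \lambda} .
\eeq
Since $\omega_{yy} > 0$, a branch $y = Y(x) > y_1$ of ${\cal C}$ starts from $(x_1,y_1)$ towards the right. As long as (\ref{horizontal}) holds, this branch cannot meet $y = y_1$, and the convexity of $\omega$ in $y$ gives $\omega_y > 0$ on it, together with
$$
\omega_y(x,Y(x))^2 \ge 2 \lambda \bigl( \omega_* - \omega(x,y_1) \bigr).
$$
As ${\cal C}$ is compact, the branch continues up to $x = x_1 + 2 \gamma / \lambda$. There we find $\omega_y^2 \ge 2 \gamma^2$, which contradicts (\ref{gamma}).

Thus $\omega_y$ has a fixed sign on ${\cal C}$, say positive, and by convexity ${\cal C}$ is a graph over $\tit$. By (\ref{steady}), $\omega_y = 0$ at every vertical point, so all of them lie below ${\cal C}$. As $v = 0$ on ${\cal C}$, Proposition \ref{localization} (i) shows that $v = 0$ above ${\cal C}$. By Lemma \ref{UC}, $v \equiv 0$, a contradiction. If $\omega_y < 0$ on ${\cal C}$, we exchange above and below. The point $q$ therefore does not exist.

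\subsubsection*{\it Step $3$: The sign of $w$}

Moving along vertical lines from the edge $y = a$, we obtain $w < 0$ at the interior points where $\omega_y < 0$. We claim that $w > 0$ at the interior points where $\omega_y > 0$. This follows in the same way if $w$ and $\omega_y$ are positive on $y = b$.

In the remaining case, $b = 1$. Let ${\cal X}$ be a component of $\{ x : \omega_y(x,1) > 0 \}$. Over ${\cal X}$, $\omega_y$ vanishes on a smooth graph $\Gamma$, and $w$ has a fixed sign between $\Gamma$ and the wall. Assume that this sign is negative.

If $\omega_x \ne 0$ at a point of $\Gamma$, then $w = G'(\omega) \omega_y$ near this point. Two nearby points of the same vertical line, on both sides of $\Gamma$ and with the same vorticity, would give opposite signs to $w$, which is not the case. Hence $\omega_x = 0$ on $\Gamma$. The function $\min_{a \le y \le 1} \omega(x,y)$ is thus constant on ${\cal X}$, and smaller than the value of $\omega$ on the wall. At an end point of ${\cal X}$ it would be equal to this value, so ${\cal X} = \tit$ and $w \le 0$ in $S$.

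But the flow has a vertical point, which is interior to $S$. Near this point $\omega = F(\psi)$ and $\Delta w = F'(\psi) w$. By the strong maximum principle, $w$ vanishes on an open set, which contradicts the finite type. This proves the claim.

We conclude that $v \Delta v = v^2 \omega_y / w \ge 0$ on a dense subset of $S$, and thus in all of $S$.
\end{proof}


\section{Rigidity}


\subsection{End of the proof of Theorem \ref{main}}


Let $(w_j,v_j)$ be non shear steady flows which converge to $(W,0)$ in $C^\infty(M)$. We have to prove (C1), (C2) and (C3). By (A1), these flows have finite type for large $j$.

\subsubsection*{\it Step $1$: Conditions (C1) and (C2)}

Each flow has a vertical point, by Proposition \ref{localization}. Proposition \ref{symmetry} then gives a centre $y_0$ of $W$. By (A2) and the same proposition, the vertical points of $(w_j,v_j)$ converge uniformly to the line $y = y_0$.

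Assume that $W$ changes sign at an interior point $y_1 \ne y_0$, say $y_1 > y_0$. For small $r$ and large $j$, $w_j$ has opposite signs on the lines $y = y_1 \pm r$, and all the vertical points lie below $y = y_1 - r$.

A component of $\{ v_j \ne 0 \}$ which meets $\{ y \ge y_1 + r \}$ contains a vertical point. It thus contains a path which crosses the strip $|y - y_1| \le r$. On this path $w_j$ vanishes somewhere in the strip, which gives a vertical point in the strip and is impossible. Hence $v_j = 0$ for $y \ge y_1 + r$, and $v_j \equiv 0$ by Lemma \ref{UC}. This contradiction proves (C2).

\subsubsection*{\it Step $2$: No concentration}

We now assume that $y_0$ has order $1$ or $3$, and we construct a neutral mode. We follow the compactness scheme used for Couette flow in \cite{LZ}. The new difficulty is that
$$
\widetilde v_j = v_j / \| v_j \|_{L^\infty}
$$
could concentrate at the zeros of $W$. We fix a small $r$ and set $S(z) = M \cap \{ |y - z| \le r \}$ for each zero $z$ of $W$. For large $j$, $|w_j|$ is bounded from below on the edges of $S(z)$ which are not walls.

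If $z \ne y_0$, then $S(z)$ contains no vertical point, and Proposition \ref{localization} (ii) gives
\beq \label{barrier}
|\widetilde v_j| \lesssim |w_j| \sup_{\partial S(z)} |\widetilde v_j| \qquad \hbox{in} \quad S(z).
\eeq

If $y_0$ has order $3$, then up to a reflection in $y$ and a change of sign we may assume that $y_0 \ne -1$ and $W'''(y_0) > 0$. Lemma \ref{cubic} then applies in $S(y_0)$ for large $j$. Hence $v_j^2$ is subharmonic there, and
\beq \label{subharmonic}
\sup_{S(y_0)} |\widetilde v_j| \le \sup_{\partial S(y_0)} |\widetilde v_j| .
\eeq

If $y_0$ is simple, then $|\partial_y w_j|$ is bounded from below in $S(y_0)$. On each vertical segment of $S(y_0)$, let $y_*$ be the point where $|w_j|$ is smallest, so that $|y - y_*| \lesssim |w_j|$. Either $w_j = 0$ at $y_*$, or $y_*$ lies on a wall. In both cases, by (\ref{steady}) and (\ref{wall}), one of $v_j$ and $\Delta w_j$ vanishes at $y_*$. Since $\Delta \widetilde v_j = \widetilde v_j \Delta w_j / w_j$, we get
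$$
\| \Delta \widetilde v_j \|_{L^\infty(S(y_0))} \lesssim \| \widetilde v_j \|_{C^1(S(y_0))} .
$$
On the rest of the strip $|y - y_0| \le 2r$ we simply have $\Delta \widetilde v_j \lesssim 1$. Elliptic estimates give
$$
\| \widetilde v_j \|_{C^{1,1/2}(S(y_0))} \lesssim 1 + \| \widetilde v_j \|_{C^1(S(y_0))} .
$$
By interpolation, $\widetilde v_j$ is bounded in $C^{1,1/2}(S(y_0))$, and $\Delta \widetilde v_j$ is bounded in $S(y_0)$.

\subsubsection*{\it Step $3$: Passage to the limit}

Let $\Sigma$ be the set of zeros of $W$, from which we remove $y_0$ if it is simple. On $M' = M \cap \{ y \notin \Sigma \}$, $\Delta \widetilde v_j$ is locally bounded. A subsequence of $\widetilde v_j$ thus converges, locally uniformly in $M'$ and weakly in $H^2_{loc}(M')$, to a bounded solution $\widetilde v$ of
$$
W \Delta \widetilde v = W'' \widetilde v .
$$
By (\ref{barrier}) and (\ref{subharmonic}), the supremum of $|\widetilde v_j|$ over a fixed compact subset of $M'$ is bounded from below. Hence $\widetilde v \not\equiv 0$.

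Since $\int_\tit \widetilde v \, dx = 0$, some Fourier coefficient $\phi(y)$ of $\widetilde v$, with wave number $k \ge 1$, is not identically zero. It solves (\ref{Ray}) outside $\Sigma$. Near $\Sigma$ we have $\phi \lesssim W$, by (\ref{barrier}) at the zeros other than $y_0$, and by (\ref{Frobenius}) at a centre of order $3$. Near a simple centre, $W''/W$ is analytic. Therefore $\phi'' = (k^2 + W''/W) \phi$ is bounded outside $\Sigma$, and $\phi(\pm 1) = 0$.

By (C2), the interior points of $\Sigma$ are multiple zeros of $W$, so $\phi$ and $\phi'$ tend to $0$ at these points. Thus $\phi \in H^2 \cap H^1_0(-1,1)$ is a neutral mode. This proves (C3) and Theorem \ref{main}.


\subsection{Proof of Corollary \ref{power}}


At a centre, $U'' = 0$. Hence $y^n - c$ has a centre only if $n$ is odd and $c = 0$, in which case $y_0 = 0$ has order $n$ and (C2) holds.

Let $n \ge 3$ be odd, and let $\phi \in H^2 \cap H^1_0$ solve (\ref{Ray}). If $c$ is real, $\phi$ vanishes at the possible zero of $W$. This follows from (\ref{Frobenius}) if $c = 0$, and from $\phi'' \in L^2$ if $c \ne 0$, since then $W'' \ne 0$ at this zero. Lemma \ref{between} gives $\phi \equiv 0$.

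If $c$ is not real, we use the classical argument of Rayleigh and Fj{\o}rtoft. We have
$$
\int_{-1}^1 \Bigl( |\phi'|^2 + k^2 |\phi|^2 + {U'' (U - \bar c) \over |U - c|^2} |\phi|^2 \Bigr) dy = 0 .
$$
The imaginary part shows that the term containing $\bar c$ has zero integral. As $U U'' \ge 0$, again $\phi \equiv 0$. Theorem \ref{main} now gives (i), as well as the rigidity of $U$ in (ii) and (iii).

A non shear steady flow close enough to $(y^3,0)$ in $C^3$ satisfies the assumptions of Lemma \ref{cubic} with $S = M$ and $\lambda = 5$. Then $v^2$ is subharmonic and vanishes on the walls, so $v \equiv 0$. This contradiction proves (ii).

Finally, let $n$ be even, and assume that non shear steady flows converge to $(y^n,0)$ in $C^N$. Their vertical points approach $y = 0$. With the notation of section \ref{secsym},
$$
A = {s_1^{n+1} - s_2^{n+1} \over (n+1)(s_1 - s_2)}, \qquad B = n \, {s_1^{n-1} - s_2^{n-1} \over s_1 - s_2} .
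$$
These homogeneous polynomials have degrees $n$ and $n - 2$. They have no common factor, since $n + 1$ and $n - 1$ are coprime. By B\'ezout's theorem, $d_K(A,B) \le n(n-2)$ for every $K$. On the other hand, the proof of (\ref{colength}) for a given $K$ only uses the convergence of $K + 1$ derivatives of the velocity. Taking $K = n(n-2) + 1 = N - 1$ gives a contradiction, which proves (iii).


\section{Appendix}


We prove Lemma \ref{UC} with a standard Carleman estimate. Let $y_1$ be the smallest number such that $v = 0$ for $y \ge y_1$, and assume that $-1 < y_1 < 1$. The other wall is treated in the same way. We use $d = y_1 - y$ as vertical variable.

The function $v$ vanishes to infinite order at $d = 0$. As $w_x = - v_y$, the Taylor coefficients of $w$ at $d = 0$ do not depend on $x$. Since the flow has finite type, $w = a \, d^m + O(d^{m+1})$ for some constants $a \ne 0$ and $m \ge 0$, and $\Delta w = O(d^{m-2})$. By (\ref{steady}), there exist $C_0$ and $d_0 > 0$ such that
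\beq \label{Hardy}
|\Delta v| \le C_0 \, d^{-2} |v| \qquad \hbox{for} \quad 0 < d < d_0 .
\eeq

Let $z$ be a smooth function which vanishes to infinite order at $d = 0$ and equals $0$ for $d \ge d_0$. Let $\tau \ge 2$ and $\zeta = d^{-\tau} z$. Then $d^{-\tau} \Delta z = {\cal S} \zeta + {\cal A} \zeta$, where
$$
{\cal S} = \Delta + {\tau^2 \over d^2}, \qquad {\cal A} = {2 \tau \over d} \partial_d - {\tau \over d^2} .
$$
Integrating by parts over $\tit \times (0,d_0)$, we obtain
$$
2 \int {\cal S} \zeta \, {\cal A} \zeta = 4 \tau \int {(\partial_d \zeta)^2 \over d^2} + (4 \tau^3 - 6 \tau) \int {\zeta^2 \over d^4} .
$$
Consequently,
\beq \label{Carleman}
\tau^3 \int d^{-2 \tau - 4} z^2 \le \int d^{-2 \tau} |\Delta z|^2 .
\eeq
We apply (\ref{Carleman}) to $z = \chi(d) v$, where $\chi$ is a cut-off equal to $1$ for $d \le d_0/2$. Using (\ref{Hardy}),
$$
(\tau^3 - C_0^2) \int_{d < d_0/2} d^{-2 \tau - 4} v^2 \le C \, (d_0/2)^{-2 \tau},
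$$
with $C$ independent of $\tau$. Letting $\tau \to \infty$ gives $v = 0$ for $d < d_0/2$, which contradicts the choice of $y_1$.


\end{document}
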